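# Randomized greedy MIS is fast at every vertex of every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Nguyen–Onak recursion decides whether a vertex belongs to the randomized greedy maximal independent set. Its cost from a random vertex has been understood since 2009. From a worst-case vertex of a general graph, the best known bound was exponential in the maximum degree Δ. We prove that, from every vertex of every graph, the recursion visits O(Δ²) vertices in expectation, and O(Δ² log(2/δ)) vertices with probability at least 1−δ. Both bounds are optimal, already on trees. It follows that randomized greedy is a local computation algorithm with O(Δ³ log n) probes, for both maximal independent set and maximal matching.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge2$. Give the vertices i.i.d. continuous ranks $r_v$. Scan them in increasing rank, adding a vertex to $I$ if it has no neighbor already in $I$. The result is the randomized greedy maximal independent set (MIS). Nguyen and Onak [NO] proposed the following membership test.

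> **MIS($v$).** Go through the neighbors $w$ of $v$ with $r_w<r_v$, in increasing rank, calling MIS($w$). Return NO as soon as a call returns YES. If none does, return YES.

Fix a root $\rho$, and let $Q$ be the set of vertices called during MIS($\rho$), including $\rho$. When answers are cached within the execution, as in [Beh], the procedure reads $|Q|$ adjacency lists and makes at most $\Delta|Q|$ calls. On a tree, no vertex is called twice.

### Previous results

- Nguyen and Onak [NO] proved $\mathbb E|Q|\le 2^{O(\Delta)}$. They conjectured that stopping at the first YES does much better, suggesting quasi-polynomial growth. Reingold and Vardi [RV] obtained $2^{O(\Delta)}\operatorname{polylog} n$ with high probability.
- Yoshida, Yamamoto and Ito [YYI] proved an $O(\Delta)$ expected bound for a *uniformly random* root. See [DMM] for a simpler proof.
- For a *given* root, Behnezhad [Beh], writing about the special case of matching, called a $\operatorname{poly}(\Delta,\log n)$ bound "a major open question".
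- Dalirrooyfard, Makarychev, Mitrović and Ramachandran [DMMR] recently proved $\mathbb E|Q|\le\Delta^{O(1)}$ for every root of a *tree*.
- Kapralov, Mitrović, Norouzi-Fard and Tardos [KMNT] proved a lower bound of $\Omega(\varepsilon\Delta^{2-\varepsilon})$, hence $\Omega(\Delta^2/\log\Delta)$. It is stated for matching and also applies to MIS on trees, as noted in [DMMR].
- Ghaffari [Gha] designed a *different* local algorithm for MIS, with $\operatorname{poly}(\Delta)\log n$ probes. He noted that its exponent "is not small" and asked for a better dependence on $\Delta$, such as linear or quadratic.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every graph and every root,
$$\mathbb E\exp\big(|Q|/(C\Delta^2)\big)\le2 .$$
In particular, $\mathbb E|Q|\le C\Delta^2$, and $\Pr[|Q|>C\Delta^2\lambda]\le2e^{-\lambda}$ for all $\lambda>0$.

**Theorem 2.** There is an absolute constant $c>0$ such that the following hold for all sufficiently large $\Delta$.

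(a) Some rooted tree of maximum degree at most $\Delta$ has $\mathbb E|Q|\ge c\Delta^2$.

(b) For every power of two $m$, some such tree has $\Pr[|Q|\ge c\Delta^2m]\ge c^m$.

Thus the worst-case value of $\mathbb E|Q|$ is $\Theta(\Delta^2)$, and the tail in Theorem 1 is optimal up to constants.

**Corollary 3.** MIS and maximal matching (with edge queries) have local computation algorithms with the following guarantee. With probability $1-1/\operatorname{poly}(n)$, every query is answered by reading $O(\Delta^2\log n)$ adjacency lists, hence with $O(\Delta^3\log n)$ probes. A seed of $O(\Delta^3\log^2n)$ bits suffices.

Ghaffari counts individual probes, so in his measure our dependence on $\Delta$ is cubic.

We also obtain a quasi-polynomial bound for the recursion with no cache.

**Theorem 4.** For every graph, root and $\delta\in(0,1/2)$, with probability at least $1-\delta$ the uncached recursion has depth $O(\log^2(\Delta/\delta))$ and makes at most $\exp(O(\log^2(\Delta/\delta)))$ calls.

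We do not prove a polynomial bound on the *expected* number of uncached calls in graphs with cycles. An exponential tail is impossible for that quantity. Indeed, chain $k$ four-cycles together at opposite corners. With probability at least $1/(3k+1)!$, the ranks decrease along the chain, and the uncached recursion makes at least $2^k$ calls.

### The idea

We start from the one-hop lemma in Mitrović and Sheu's proof that the recursion depth is $O(\log n)$ [MS], which builds on Fischer and Noever [FN]. A vertex with many surviving neighbors is unlikely to survive an earlier, protected interval of ranks. This survival cost pays for a union bound over query paths. The tree analysis in [DMMR] uses a related tradeoff.

We apply the survival estimate to the *whole* surviving part of $Q$ at once, so cycles and overlapping neighborhoods need no separate treatment. The union bound then runs over all possible surviving parts. We weight each by its probability of being the query set in a reference experiment with slower clocks, much as one counts connected sets by percolation. This yields one inequality (Lemma 7), from which Theorem 1 follows by calculus.

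## 2. Preliminaries

Only the order of the ranks matters, so we take them to be exponential with mean 1 and view them as times. Write $N[S]$ for the closed neighborhood of $S$, and put $D=\Delta+1$.

The *death time* of $v$ is
$$d_v=\min\{r_w:w\in N[v]\cap I\}\le r_v .$$
MIS($v$) calls a neighbor $w$ exactly when $r_w\le d_v$. In that case
$$d_w\le r_w\le d_v. \tag{1}$$

Let $L_t=\{v:d_v>t\}$ be the set of vertices alive at time $t$. Let $\mathcal F_t$ record which ranks are at most $t$, together with their values. Then $L_t$ is $\mathcal F_t$-measurable, and given $\mathcal F_t$ the ranks on $L_t$ are i.i.d. with law $t+\mathrm{Exp}(1)$. So $(L_t)$ is a Markov chain in which each $w\in L$ triggers the transition $L\to L\setminus N[w]$ at rate 1.

Put $A_t=Q\cap L_t$. Vertices of $L_t$ have the same death times in $G[L_t]$ as in $G$. By (1), a chain of calls that ends in $L_t$ lies entirely in $L_t$. Hence:

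> If $\rho\in L_t$, then $A_t$ is the query set of $\rho$ in $G[L_t]$. Otherwise $A_t=\emptyset$.

Define $h_w=\max\{d_v:v\in Q\cap N[w]\}$, with $\max\emptyset=0$. Then
$$h_w>t\iff w\in N[A_t],\qquad\text{and, for }w\ne\rho,\quad w\in Q\iff r_w\le h_w. \tag{2}$$

The first lemma is a version for sets of the survival estimate behind the one-hop lemma of [MS].

**Lemma 5 (survival).** For fixed $S\subseteq V$ and $0\le u\le t$, let $X_S=\int_u^t|N[S]\cap L_s|\,ds$. Then
$$\mathbb E\big[\mathbf 1\{S\subseteq L_t\}\,e^{X_S}\mid\mathcal F_u\big]=\mathbf 1\{S\subseteq L_u\}.$$

*Proof.* Let $F(L)=\mathbf 1\{S\subseteq L\}$. If $S\subseteq L$, the transition triggered by $w\in L$ removes a vertex of $S$ exactly when $w\in N[S]$. The generator of the finite chain therefore maps $F$ to $-|N[S]\cap L|\,F(L)$. By Dynkin's formula and the product rule, $F(L_t)\exp\big(\int_u^t|N[S]\cap L_s|\,ds\big)$ is a martingale in $t\ge u$. ∎

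Next we compute the law of a query set. Let $\rho\in S$, and let $x$ assign distinct finite ranks to $S$. Call $(S,x)$ a *certificate* if the query set of $\rho$ in $G[S]$, under $x$, is all of $S$. For $w\in V$, let $h_w(S,x)$ be the largest death time, computed in $G[S]$, of a vertex of $S\cap N[w]$. It is 0 if there is no such vertex.

**Lemma 6 (certificates).** Let $\rho\in S\subseteq U\subseteq V$. Give the vertices of $U$ ranks in $(0,\infty]$, where rank $\infty$ means that the vertex is deleted, finite ranks are distinct, and $r_\rho<\infty$. The query set of $\rho$ in $G[U]$ is $S$ if and only if $(S,r|_S)$ is a certificate and $r_w>h_w(S,r|_S)$ for all $w\in U\setminus S$. In that case the death times on $S$ agree in $G[S]$ and $G[U]$.

*Proof.* Suppose the query set in $G[U]$ is $S$. Deleting vertices that are never called does not change the execution. The execution determines $d_v$ for each called $v$: it is the rank of the neighbor that answered YES, or $r_v$ if none did. So $(S,r|_S)$ is a certificate with the same death times. A vertex $w\notin S$ is not called, so $r_w>d_v$ for every neighbor $v\in S$.

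Conversely, assume the two conditions, and induct on the rank of $v\in S$. Every neighbor of $v$ in $U$ whose rank is at most the death time of $v$ in $G[S]$ belongs to $S$. By induction, these neighbors give the same answers in both graphs. So $v$ makes the same calls and gives the same answer in both graphs. ∎

Consequently, suppose the ranks on $U$ are independent, with laws $\mu_w$ having no finite atoms. Then the query set and its ranks have joint law
$$\mathbf 1\{(S,x)\text{ is a certificate}\}\ \prod_{v\in S}\mu_v(dx_v)\prod_{w\in U\setminus S}\bar\mu_w\big(h_w(S,x)\big), \tag{3}$$
where $\bar\mu(h)=\mu((h,\infty])$.

## 3. The main inequality

Call a random variable $Y\ge0$ *tame* if $\mathbb Ee^Y\le2$. By Jensen's inequality and Tonelli's theorem, an average of tame variables against a fixed probability measure is tame. No independence is needed. We also use the Orlicz norm
$$\|Z\|=\inf\{c>0:\mathbb Ee^{|Z|/c}\le2\}.$$
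An integral of tame variables against a fixed measure of mass $m$ has norm at most $m$.

Fix $T=4$, and let $\ell_t(s)=\max\{0,\min(s,T)-t\}$. For $0\le u\le t\le T$, define
$$
\begin{aligned}
H(t)&=|A_t\setminus\{\rho\}|,\\
g(t,u)&=|N[A_t]\cap L_u|=|\{w:h_w>t,\ d_w>u\}|,\\
M(t,u)&=\int_t^Tg(s,u)\,ds=\sum_{w\in L_u}\ell_t(h_w),\\
R(t)&=\sum_{w\in L_t\setminus\{\rho\}}\ell_t\big(\min(r_w,h_w)\big).
\end{aligned}
$$
Both $g$ and $M$ are nonincreasing in each argument. Also $|A_t|\le g(t,t)$ and $0\le R(t)\le M(t,t)$.

**Lemma 7.** For all $0\le u\le t\le T$ and $a>0$, there is a tame $Y$ such that
$$\int_u^tg(t,s)\,ds+H(t)\ln a+(1-a)R(t)\le a\big[M(t,u)-M(t,t)+g(T,u)\big]+Y. \tag{4}$$

*Proof.* Let $W$ be the left side of (4) minus $a[M(t,u)-M(t,t)+g(T,u)]$, and take $Y=\max(W,0)$. This choice is jointly measurable in the parameters. If $\rho\notin L_t$, then $A_t=\emptyset$ and every $h_w\le t$, so $W=0$. It therefore suffices to prove
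$$\mathbb E\big[\mathbf 1\{\rho\in L_t\}\,e^W\big]\le1. \tag{5}$$

*The reference experiment.* Let $\mu$ be the law of $t+\mathrm{Exp}(1)$. Define a law $\nu$ on $(t,\infty]$ as follows. Run a clock of rate $a$ from time $t$. If it rings by time $T$, output the ringing time. Otherwise output $\infty$ with probability $e^{-a}$, and $T+\mathrm{Exp}(1)$ with probability $1-e^{-a}$.

Let $\varphi=d\nu/d\mu$ on $(t,\infty)$. For finite $s>t$ and finite $h\ge0$,
$$
\begin{aligned}
\varphi(s)&\ge a\exp\big((1-a)\ell_t(s)-a\mathbf 1\{s>T\}\big),\\
\bar\nu(h)/\bar\mu(h)&\ge\exp\big((1-a)\ell_t(h)\big),\\
\bar\nu(h)&\ge\exp\big(-a\ell_t(h)-a\mathbf 1\{h>T\}\big).
\end{aligned} \tag{6}
$$
For arguments at most $T$, these are equalities. Above $T$, they follow from $1-e^{-a}\ge ae^{-a}$ and
$$\varphi(s)=(1-e^{-a})e^{(1-a)(T-t)},\qquad \bar\nu(h)=e^{-a(T-t)}\big[e^{-a}+(1-e^{-a})e^{-(h-T)}\big].$$

Given $L_u\ni\rho$, assign fresh independent ranks to $L_u$, with law $\mu$ at $\rho$ and law $\nu$ elsewhere. Let $\pi(S)$ be the probability that the query set of $\rho$ in $G[L_u]$ is then $S$. Put $\pi\equiv0$ if $\rho\notin L_u$. The weights $\pi(S)$ are $\mathcal F_u$-measurable and sum to at most 1.

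*Change of measure.* On the event $\rho\in L_t$, define
$$\Lambda=\prod_{v\in A_t\setminus\{\rho\}}\varphi(r_v)\prod_{w\in L_t\setminus A_t}\frac{\bar\nu(h_w)}{\bar\mu(h_w)}\prod_{w\in L_u\setminus L_t}\bar\nu(h_w).$$
Suppose $A_t=S$. For $w\in N[S]$, we have $h_w=h_w(S,r|_S)$, since the death times on $S$ agree in $G$, $G[L_t]$ and $G[S]$. For $w\notin N[S]$, both numbers are at most $t$, where $\bar\mu=\bar\nu=1$. So in $\Lambda$ we may replace each $h_w$ by $h_w(S,r|_S)$.

Given $\mathcal F_t$, the law of $(A_t,r|_{A_t})$ is (3) with $U=L_t$ and every rank law equal to $\mu$. Multiplying it by $\Lambda$ gives exactly (3) for the reference experiment, restricted to sets $S\subseteq L_t$. Each $X_S$ is $\mathcal F_t$-measurable. Therefore
$$\mathbb E\big[\mathbf 1\{\rho\in L_t\}\,\Lambda e^{X_{A_t}}\mid\mathcal F_t\big]=\sum_S\pi(S)\,\mathbf 1\{S\subseteq L_t\}\,e^{X_S}.$$
Now condition on $\mathcal F_u$ and apply Lemma 5 to each $S$. This gives
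$$\mathbb E\big[\mathbf 1\{\rho\in L_t\}\,\Lambda e^{X_{A_t}}\big]\le1. \tag{7}$$

*Estimating $\Lambda$.* Apply the three bounds in (6) to the three products in $\Lambda$.

- By (2), $\min(r_w,h_w)$ equals $r_w$ on $A_t\setminus\{\rho\}$ and equals $h_w$ on $L_t\setminus A_t$. So the terms with coefficient $1-a$ add up to $(1-a)R(t)$.
- The terms $\ell_t(h_w)$ in the third product add up to $M(t,u)-M(t,t)$.
- Each vertex contributes at most one indicator. A vertex with a nonzero indicator lies in $L_u$ and has $h_w>T$, so there are at most $g(T,u)$ of them.

Hence
$$\ln\Lambda\ge H(t)\ln a+(1-a)R(t)-a\big[M(t,u)-M(t,t)+g(T,u)\big].$$
Since $X_{A_t}=\int_u^tg(t,s)\,ds$, we have $e^W\le\Lambda e^{X_{A_t}}$. So (7) implies (5). ∎

## 4. Proof of Theorem 1

### Two consequences of Lemma 7

First take $u=t$ and $a=e^\kappa$, with $0<\kappa\le1$. Since $e^\kappa-1\le\kappa+\kappa^2$ and $e^\kappa\le3$,
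$$H(t)\le(1+\kappa)R(t)+\frac{3g(T,t)+Y_{t,\kappa}}{\kappa}\qquad(0\le t\le T), \tag{8}$$
where $Y_{t,\kappa}$ is tame.

Next fix $t\in(0,T]$ and take $a=u/t$. Average (4) over $u\in(0,t)$ with density $1/(2\sqrt{tu})$. Under this density, $\Pr[u\le s]=\sqrt{s/t}$, the mean of $a$ is $1/3$, and the mean of $\ln a$ is $-2$. Therefore
$$
\begin{aligned}
\frac1{\sqrt t}\int_0^t\sqrt u\,g(t,u)\,du\le{}&2H(t)-\tfrac23R(t)-\tfrac13M(t,t)\\
&+\frac1{2t^{3/2}}\int_0^t\sqrt u\,\big[M(t,u)+g(T,u)\big]\,du+Y_t,
\end{aligned} \tag{9}
$$
where $Y_t$ is tame.

Define
$$B=\int_0^T\sqrt u\,g(T,u)\,du,\qquad \Phi(t)=\sqrt t\int_0^t\sqrt u\,M(t,u)\,du .$$
Monotonicity in $u$ gives, for $0<t\le T$,
$$g(T,t)\le\frac{3B}{2t^{3/2}},\qquad M(t,t)\le\frac{3\Phi(t)}{2t^2}. \tag{10}$$

### Step 1: bounding $B$

At $t=T=4$, both $R$ and $M$ vanish, and $H(T)\le g(T,T)\le3B/16$. So (9) gives
$$\frac B2\le\frac{3B}8+\frac B{16}+Y_T .$$
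Thus $B\le16Y_T$, and $\|B\|\le16$.

### Step 2: bounding $\Phi$

We can write
$$\Phi(t)=\tfrac23\sqrt t\sum_w\min(t,d_w)^{3/2}\,\ell_t(h_w).$$
So $\Phi$ is continuous and piecewise smooth, with $\Phi(T)=0$. Outside a finite set of times,
$$-\Phi'(t)=\sqrt t\int_0^t\sqrt u\,g(t,u)\,du-\frac{\Phi(t)}{2t}-tM(t,t).$$
Multiply (9) by $t$ and substitute. The terms $\Phi(t)/(2t)$ cancel, leaving
$$-\Phi'(t)\le t\Big[2H(t)-\tfrac23R(t)-\tfrac43M(t,t)\Big]+\frac B{2\sqrt t}+tY_t .$$

Apply (8) with $\kappa=\sqrt t/2\le1$, and use $R(t)\le M(t,t)$. The bracket is at most
$$\sqrt t\,M(t,t)+\frac{12g(T,t)+4Y_{t,\sqrt t/2}}{\sqrt t}.$$
Together with (10), this gives
$$-\Phi'(t)\le\frac3{2\sqrt t}\,\Phi(t)+\eta(t),$$
where
$$\eta(t)=12\sqrt t\,g(T,t)+\frac B{2\sqrt t}+4\sqrt t\,Y_{t,\sqrt t/2}+tY_t\ \ge0 .$$

It follows that $-(e^{3\sqrt t}\Phi(t))'\le e^6\eta(t)$. Integrating from $t$ to $T$ shows that, for all $t\in(0,T]$,
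$$\Phi(t)\le Z:=e^6\int_0^T\eta(s)\,ds=e^6\Big(14B+\int_0^T\big(4\sqrt s\,Y_{s,\sqrt s/2}+sY_s\big)\,ds\Big).$$
By Step 1 and tameness, $\|Z\|=O(1)$.

### Step 3: counting $Q$

Use (8) with $\kappa=1$, then (10) and $\sqrt t\le2$. This gives
$$H(t)\le\frac{3Z+9B}{t^2}+Y_{t,1}\qquad(0<t\le T). \tag{11}$$
At $t=0$, we have $A_0=Q$, and (8) gives
$$|Q|\le1+2M(0,0)+3g(T,0)+Y_{0,1}.$$

Now $g(s,0)=|N[A_s]|\le D|A_s|$. In particular, $g(T,0)\le Dg(T,T)\le DB$. To bound $M(0,0)=\int_0^Tg(s,0)\,ds$, split the integral at $s=1/(4D)$. Below this point use $|A_s|\le|Q|$. Above it use $|A_s|\le1+H(s)$ and (11). We obtain
$$2M(0,0)\le\frac{|Q|}2+8D^2(3Z+9B)+2D\int_0^T(1+Y_{s,1})\,ds .$$
Hence
$$\frac{|Q|}2\le1+8D^2(3Z+9B)+2D\int_0^T(1+Y_{s,1})\,ds+3DB+Y_{0,1}.$$
By the triangle inequality, the right side has norm $O(D^2)$. This proves the exponential moment bound. The other two claims follow from Jensen's and Markov's inequalities. ∎

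## 5. Proof of Theorem 2

In this section the ranks are uniform on $[0,1]$. In a rooted tree the recursion moves only from parents to children, and a call depends only on the subtree of the called vertex. The *answer* of a vertex means its answer within its own subtree.

**Part (a).** In the spirit of [KMNT], we modify the top of a regular tree. We first allow infinite trees. The recursion is almost surely finite, because the expected number of decreasing paths from a vertex is at most $\sum_j\Delta^j/j!$, whatever its rank.

Put $k=\lfloor(\Delta-2)/2\rfloor$ and $b=2k+1$. Consider the root of the infinite $b$-ary tree. Let $1-f(x)$ be the probability that it has rank below $x$ and answers YES. Given rank $x$, it answers YES with probability $f(x)^b$. So $f'=-f^b$ and $f(0)=1$, which gives
$$f(x)=(1+2kx)^{-1/(2k)}.$$

Let $q(x)$ be the expected number of calls, given that the root has rank $x$. A child of rank $y<x$ is called exactly when no sibling has rank below $y$ and answers YES. Thus
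$$q(x)=1+b\int_0^xf(y)^{2k}q(y)\,dy,\qquad\text{so}\qquad q(x)=(1+2kx)^{b/(2k)}\ge1+2kx .$$

A *middle vertex* has $k$ children, each the root of a $b$-ary tree. It answers YES with probability
$$\int_0^1f(x)^k\,dx\le\sqrt{2/k}.$$
Given rank $x$, its expected number of calls is at least
$$k\int_0^xf(y)^kq(y)\,dy\ge k\int_0^x\sqrt{2ky}\,dy\ge0.9\,(kx)^{3/2}.$$

Let $\rho$ have $k'=\lfloor\sqrt{k/8}\rfloor$ middle vertices as children, and fix one of them. With probability at least $1/2$, all its siblings answer NO. It is then called whenever its rank is below $r_\rho$. By independence,
$$\mathbb E|Q|\ge\frac{k'}2\int_0^1(1-x)\cdot0.9\,(kx)^{3/2}\,dx=\Omega(\Delta^2).$$

Finally, truncate the tree at a large depth. Almost surely the query set is unchanged once the depth is large enough. By Fatou's lemma, some finite truncation has $\mathbb E|Q|=\Omega(\Delta^2)$.

**Part (b).** For this finite tree, Theorem 1 gives $\mathbb E|Q|^2=O(\Delta^4)$. By the Paley–Zygmund inequality, $\Pr[|Q|\ge c_1\Delta^2]\ge4p$ for absolute constants $c_1,p>0$. So for one of the two answers, with probability at least $p$ the root gives that answer, has rank at most $1-2p$, and visits at least $c_1\Delta^2$ vertices.

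If that answer is YES, attach a new root above the old one and require its rank to lie in $(1-2p,1-p]$. In either case we obtain a tree $\Gamma_0$ that is *good* with probability at least $p^2$. Here good means that its root has rank at most $1-p$, answers NO, and visits at least $c_1\Delta^2$ vertices.

Build $\Gamma_{j+1}$ from a root with a single child, whose two children are the roots of copies of $\Gamma_j$. With $m=2^j$, the tree $\Gamma_j$ consists of $m$ copies of $\Gamma_0$ and a skeleton of $2(m-1)$ vertices.

Suppose that all copies are good, and that the skeleton ranks exceed $1-p$ and decrease away from the root. By induction, each branching vertex of the skeleton calls both children and answers YES, and its parent answers NO. Then $|Q|\ge c_1\Delta^2m$.

A uniformly random order on a rooted tree decreases away from the root with probability $\prod_v1/s_v$, where $s_v$ is the size of the subtree of $v$. For the skeleton,
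$$\sum_v\log_2s_v\le\sum_{i=1}^j2^{j-i+1}(i+1)\le6m .$$
So the event above has probability at least $p^{2m}\cdot p^{2m}\cdot2^{-6m}$. ∎

## 6. Proof of Corollary 3

Apply Theorem 1 with $\lambda=\Theta(\log n)$ and take a union bound over roots. With probability $1-1/\operatorname{poly}(n)$, every execution visits at most $q=O(\Delta^2\log n)$ vertices.

To shorten the seed we use bounded independence, as in [ARVX]. Take $(q+1)D$-wise independent ranks with $\Theta(\log n)$ bits each, and break ties by vertex name. This needs $O(qD\log n)$ random bits. Whether a given execution visits more than $q$ vertices is decided by adaptively reading at most $(q+1)D$ ranks. That event therefore has the same probability as under full independence. Under full independence, ties have probability $1/\operatorname{poly}(n)$, and conditional on no ties the order is uniform. So the same union bound applies. Every order yields a valid MIS.

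For matching, apply this to the line graph. It has at most $n^2$ vertices and maximum degree at most $2\Delta-2$. Each of its adjacency lists can be read from two adjacency lists of $G$. ∎

## 7. Proof of Theorem 4

We return to exponential ranks. Put $t_0=0$ and $t_j=(5/4)^{j-1}/(4D)$ for $j\ge1$. Call $(t_j,t_{j+1}]$ *window $j$*. A *$j$-path* is a path in $G[L_{t_j}]$ whose ranks are decreasing and all lie in window $j$. Let $n_{j,k}$ be the number of $j$-paths with $k$ edges that are contained in $Q$.

**Lemma 8.** $\mathbb E\,n_{j,k}\le2^{-k}D^2\,\mathbb E|Q|$.

*Proof.* Run the cached recursion, reading ranks one at a time and each at most once. It reads the ranks of $N[Q]$, so there are at most $D|Q|$ reads. Before any read, let $K$ be the set already read. Given the reads so far, the next vertex to be read is determined, and the ranks outside $K$ are i.i.d. exponential. Call a set $S$ *free* if $N[S]\cap K=\emptyset$.

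Charge each counted path $P$ to the first read of a vertex $y\in N[P]$. Just before that read, $P$ is free and contains one of the at most $D$ vertices of $N[y]$. So it suffices to prove the following claim: for fixed ranks on $K$ and a fixed vertex $x$, the expected number of free $j$-paths with $k$ edges through $x$ is at most $2^{-k}$.

Fix the number $i$ of path vertices that precede $x$, and first suppose $t=t_j>0$. Grow the path from $x$ one vertex at a time, adding first the $i$ predecessors and then the $k-i$ successors. Let $W_l(s)$ be the expected number of partial paths with $l$ added vertices that are free and contained in $L_s$.

A vertex of $K$ cannot kill a vertex of a free set $S$. Hence the event $S\subseteq L_s$ is destroyed at rate $|N[S]\cap L_s|$. For a partial path, this rate is at least the number of its alive one-vertex extensions. Consequently, for $l<k$ and $s\le t$,
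$$W_l(s)\ge W_l(s)-W_l(t)\ge\int_s^tW_{l+1}(s')\,ds'.$$
Iterating, and using that $W_k$ is nonincreasing, gives $1\ge W_0(0)\ge W_k(t)\,t^k/k!$.

Given the history up to time $t$, the ranks on a free alive path are i.i.d. with law $t+\mathrm{Exp}(1)$. The added ranks lie in $(t,5t/4]$, correctly ordered on each side of $x$, with probability at most $(t/4)^k/(i!\,(k-i)!)$. So this value of $i$ contributes at most $\binom ki4^{-k}$.

For $j=0$, the contribution is directly at most $\Delta^kt_1^k/(i!\,(k-i)!)\le\binom ki4^{-k}$. In both cases, summing over $i$ gives $2^{-k}$. ∎

Let $J$ be the least index with $t_J\ge\ln(2/\delta)$. Then $J=O(\log(\Delta/\delta))$, and $r_\rho\le t_J$ with probability at least $1-\delta/2$. By Lemma 8, Theorem 1 and Markov's inequality, with probability at least $1-\delta/2$,
$$\sum_{j<J}\sum_{k\ge0}(3/2)^k\,n_{j,k}\le z:=\frac{8JD^2C\Delta^2}{\delta}\le(\Delta/\delta)^{O(1)}.$$
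Assume both events. Then $Q$ contains at most $z$ of the $j$-paths for each $j<J$, and each of them has $O(\log z)$ vertices.

Calls of the uncached recursion correspond to chains of calls starting at $\rho$. Ranks decrease along a chain, so it splits into at most $J$ consecutive segments, one per window. Every vertex of the segment in window $j$, other than its last, calls a vertex of rank above $t_j$. By (1), it lies in $L_{t_j}$. So removing the last vertex of a segment leaves either nothing or a $j$-path in $Q$.

Each segment therefore has $O(\log z)$ vertices. Given the preceding segments, it can be chosen in at most $D(1+z)$ ways. The depth is thus $O(J\log z)$, and the number of calls is at most $(D(1+z))^J$. ∎
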